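\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,float}
\usepackage[round]{natbib}
\floatstyle{ruled}
\newfloat{algorithm}{htbp}{loa}
\floatname{algorithm}{Algorithm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{fact}[lemma]{Fact}
\theoremstyle{definition}
\newtheorem{assumption}[lemma]{Assumption}
\newcommand{\EF}[2]{\ensuremath{\mathrm{EnvyFree}[#1,#2]}}
\newcommand{\Trim}{\textsc{Trim}}
\newcommand{\st}{\operatorname{st}}
\newcommand{\Out}{\operatorname{Out}}

\title{How Much Haste Does Waste Make?\\ The Query Complexity of Connected Envy-Free\\ Cake Cutting with Free Disposal}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the division of a cake among $n$ agents when every agent must get a single interval, no envy is allowed, and some cake may be discarded. Segal-Halevi, Hassidim and Aumann showed that $O(n2^n)$ queries suffice to give each agent $1/2^{n-1}$ of the total value. Aziz and Mackenzie raised the guarantee to $1/(3n)$ with more queries. We prove that the query complexity of the best possible guarantee, $1/n$, is $2^{\Theta(n)}$, with or without randomization. Specifically: (1) a deterministic algorithm guarantees $1/n$ with $O(9^n n^5\log n)$ queries; (2) every randomized algorithm that guarantees $1/n$ needs $2^{\Omega(n)}$ queries; (3) for deterministic algorithms this bound holds already for $1/(n+n^{-5})$; (4) polynomially many queries suffice for $1/(2n-1)$.
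\end{abstract}

\section{Introduction}
In cake cutting, an interval has to be shared by $n$ agents who disagree about the values of its parts. An algorithm learns these values by asking the agents to evaluate and to mark pieces. A division is \emph{proportional} if everyone gets at least $1/n$ of the total by her own measure, and \emph{envy-free} if nobody would rather have the piece of someone else. When the cake stands for time or land, one also wants every piece to be \emph{connected}.

Connected envy-free divisions of the whole cake exist, but for $n\ge3$ no finite algorithm finds them \citep{Str08}. \citet{SHA} discovered that the obstacle disappears under \emph{free disposal}, that is, when part of the cake may be left over. Their main theorem gives each agent an envy-free interval worth at least $1/2^{n-1}$, using $O(n2^n)$ queries. They reached the proportional share for three agents, and asked whether a bounded algorithm can reach it for four or more.

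Much has changed since then. If pieces may be disconnected, even the whole cake can now be divided without envy using polynomially many queries \citep{MS26a,Aziz26}. It is therefore natural to ask a sharper question:
\begin{quote}
With free disposal, how many queries does it take to find a connected allocation that is both envy-free and proportional? Are polynomially many enough?
\end{quote}
We determine the answer up to the constant in the exponent.

\subsection{Results}
Following \citet{SHA}, call an allocation \EF{n}{M} if it is envy-free and each of the $n$ agents values her piece at $1/M$ or more. Identical valuations show that $M=n$ is the best possible. Our first result attains it, and so answers their question.

\begin{theorem}[Section \ref{sec:upper}]\label{thm:upper}
A deterministic algorithm finds a connected \EF{n}{n} allocation using $O(9^n n^5\log n)$ queries.
\end{theorem}

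Our main result is that exponential growth cannot be avoided.

\begin{theorem}[Sections \ref{sec:instances}--\ref{sec:lower}]\label{thm:lower}
Every randomized algorithm that, on every instance, finds a connected \EF{n}{n} allocation with probability at least $2/3$, makes $2^{\Omega(n)}$ queries in expectation on some instance. This holds even if all value densities are positive and piecewise constant.
\end{theorem}

Thus the deterministic and the randomized query complexity are both $2^{\Theta(n)}$. The cost comes from asking for connectivity, envy-freeness and proportionality together: any two of the three can be had with polynomially many queries. For deterministic algorithms, a polynomially small loss in value does not help.

\begin{theorem}[Sections \ref{sec:instances}--\ref{sec:lower}]\label{thm:robust}
Every deterministic algorithm that finds connected \EF{n}{n+n^{-5}} allocations makes $2^{\Omega(n)}$ queries in the worst case. In particular, no deterministic algorithm guarantees envy-free intervals worth $(1-\epsilon)/n$ with a number of queries polynomial in $n$ and $1/\epsilon$.
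\end{theorem}

A loss of a factor of two does help.

\begin{theorem}[Section \ref{sec:poly}]\label{thm:poly}
A deterministic algorithm finds a connected \EF{n}{2n-1} allocation using $O(n^6\log^2 n)$ queries.
\end{theorem}

Both algorithms call the trimming routine of \citet{Aziz26}. Theorem \ref{thm:poly} owes its polynomial bound to that routine; our contribution there is the value guarantee. Table \ref{tab} compares the results with earlier ones.

\begin{table}[ht]
\centering\small
\begin{tabular}{|l|c|c|l|}
\hline
Source & Value per agent & Queries & Type of bound\\
\hline\hline
\citet{SHA} & $1/2^{n-1}$ & $O(n2^n)$ & upper\\
\citet{AM16} & $1/(3n)$ & $n^{O(n)}$ (see \S\ref{sub:trimming}) & upper\\
\citet{EP11} & $1/n$ & $\Omega(n\log n)$ & lower, deterministic\\
\hline\hline
Theorem \ref{thm:upper} & $1/n$ & $O(9^nn^5\log n)$ & upper\\
Theorem \ref{thm:lower} & $1/n$ & $2^{\Omega(n)}$ & lower, randomized\\
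Theorem \ref{thm:robust} & $1/(n+n^{-5})$ & $2^{\Omega(n)}$ & lower, deterministic\\
Theorem \ref{thm:poly} & $1/(2n-1)$ & $O(n^6\log^2n)$ & upper\\
\hline
\end{tabular}
\caption{Connected envy-free division among $n$ agents with free disposal.}\label{tab}
\end{table}

\subsection{Related work}
\subsubsection{Free disposal and trimming}\label{sub:trimming}
The algorithms of \citet{SHA} trim pieces until the agents can be matched to pieces they prefer. \citet{AM16} introduced a stronger trimming routine, SubCore, and used it to obtain connected \EF{n}{3n} allocations. The cost of trimming was reduced to $n^{O(1)}2^n$ by \citet{YB26}, and to $O(n^5\log n)$ by \citet{Aziz26}. In view of this, the fair benchmark for Theorem \ref{thm:poly} is a value of $1/(3n)$ with polynomially many queries. Like Aziz and Mackenzie, we let a dissatisfied agent put new pieces on the table and then trim again.

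\subsubsection{Lower bounds}
Proportionality alone takes $\Theta(n\log n)$ deterministic queries \citep{EP84,EP11}. We know of no stronger earlier bound that allows free disposal. The impossibility theorem of \citet{Str08} and the $\Omega(n^2)$ bound of \citet{Pro09} concern allocations of the entire cake. So does the work of \citet{MS26b}, who show that connected $\epsilon$-envy-free division among seven or more agents needs $(1/\epsilon)^{\Omega(1)}$ queries. Their work is the closest to our lower bounds. Building on a construction of Kawase, Roy and Sanpui, they give each agent two favorite regions, encode a hidden table in the envy comparisons, and make sure that a query exposes only a few entries. Our instances share these features. Their hardness, however, comes from the precision needed for a fixed $n$. By Theorem \ref{thm:upper} there is no such hardness here, and our instances must stay hard although the algorithm may leave a gap next to every piece.

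\subsubsection{Fixed points}
We reduce from the discrete fixed-point problem in the plane. Query lower bounds for fixed points go back to \citet{HPV89}; we use the randomized bound of \citet{CT07}. Our intermediate problem is a three-valued circuit in the style of Pure-Circuit \citep{DFHM22}. As is usual in that area, we read a point several times so that a few faulty readings can be ignored.

\subsection{Paper structure}
Section \ref{sec:model} gives the model and Section \ref{sec:tools} the tools for the two algorithms. Section \ref{sec:upper} proves Theorem \ref{thm:upper}. Section \ref{sec:instances} builds the hard instances, and Section \ref{sec:lower} derives Theorems \ref{thm:lower} and \ref{thm:robust} from them. Section \ref{sec:poly} proves Theorem \ref{thm:poly}.

\section{Model and Notation}\label{sec:model}
There are $n\ge2$ agents. Agent $i$ has a non-atomic probability measure $V_i$ on the cake $[0,1]$, and we write $F_i(x)=V_i([0,x])$. A \emph{connected allocation} is a list of intervals $X_1,\dots,X_n$ with disjoint interiors; they need not cover the cake. It is \EF{n}{M} if
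\[
V_i(X_i)\ge V_i(X_j)\quad\text{and}\quad V_i(X_i)\ge 1/M\qquad\text{for all } i,j.
\]
We use the queries of \citet{RW98}. An \emph{eval} query returns $V_i([a,b])$. A \emph{mark} query, given $a$ and a feasible value $v$, returns some $b$ with $V_i([a,b])=v$. Either one amounts to at most two evaluations of $F_i$ or of its inverse. An algorithm may use arbitrary real numbers in its queries and in its output. Only queries are counted.

\section{Tools}\label{sec:tools}
\subsection{The positive-value assumption}
We describe the algorithms under the following assumption.

\begin{assumption}\label{asm}
Every $F_i$ is strictly increasing.
\end{assumption}

\begin{lemma}\label{lem:wlog}
Suppose a deterministic algorithm finds connected \EF{n}{M} allocations with $Q$ queries under Assumption \ref{asm}. Then some deterministic algorithm does so with $2Q$ queries without it.
\end{lemma}
\begin{proof}
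Let the given algorithm make at most $2Q$ evaluations of the $F_i$ and their inverses. We run it on an infinitesimal perturbation of the input. The algorithm is a function from transcripts to queries or outputs, so it extends to a field of hyperreal numbers. Let $\st$ denote the standard part.

For each agent keep a list of hyperreal pairs $(X,Y)$, strictly increasing in both coordinates, with $F_i(\st X)=\st Y$. Initially it holds $(0,0)$ and $(1,1)$. Suppose a query falls strictly between consecutive pairs $(X^-,Y^-)$ and $(X^+,Y^+)$. If it asks for the value at $X$, obtain $y=F_i(\st X)$ from the agent. Then $\st Y^-\le y\le\st Y^+$, so we can answer with some $Y\in(Y^-,Y^+)$ whose standard part is $y$. If it asks for the inverse at $Y$, obtain an $x$ with $F_i(x)=\st Y$. Moving $x$ to the nearest point of $[\st X^-,\st X^+]$ preserves this equation, and we answer with some $X\in(X^-,X^+)$ whose standard part is $x$. In both cases the new pair joins the list. For the analysis, add the output endpoints to all lists in the same way.

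For real lists of this length, strictly increasing and containing the answers and the output endpoints, the algorithm stops in time and its output satisfies the required inequalities as computed from the lists. Indeed, linear interpolation turns such lists into an instance satisfying Assumption \ref{asm}. This is a first-order statement, so it holds for hyperreal lists by the transfer principle. Standard parts preserve weak linear inequalities, so the standard parts of the output endpoints give the desired allocation.
\end{proof}

\subsection{The Trim routine}
An \emph{item} is an interval $[a,b]$ with $a<b$, and a \emph{prefix} of it is an interval $[a,x]$ with $a\le x\le b$. The prefix is \emph{whole} if $x=b$ and \emph{shortened} otherwise. An \emph{assignment} gives agents prefixes of distinct items. An agent \emph{prefers} an assigned piece if no assigned piece is worth more to her.

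\begin{fact}[\citealp{Aziz26}]\label{fact:trim}
Given $r$ disjoint items and $r$ agents, a deterministic routine \Trim{} finds with $O(r^5\log r)$ queries an envy-free assignment to all the agents with the following property. Every shortened piece ends a chain of pieces that starts at a whole piece, and in which each later piece is preferred by the holder of an earlier one.
\end{fact}

Aziz keeps suffixes; the version above is the mirror image. The valuations need not be normalized. Note that some piece is always whole.

\subsection{The domination lemma}
The next two lemmas are forms of a standard argument for matching markets \citep{DG85}; see also \citet{Aziz26}.

\begin{lemma}\label{lem:compare}
Consider two envy-free assignments, and let $N$ be a set of agents who get pieces in both, of values $u_i$ and $u'_i$ respectively. Let $i\in N$ have $u_i>u'_i$. Suppose that $i$ holds $X$ in the first assignment, and that the second assigns a prefix $X'$ of the same item. Then $X'\subsetneq X$, and every $k\in N$ who prefers $X'$ in the second assignment has $u_k>u'_k$.
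\end{lemma}
\begin{proof}
We have $V_i(X)=u_i>u_i'\ge V_i(X')$, so $X'\subsetneq X$. Hence $u_k\ge V_k(X)>V_k(X')=u'_k$.
\end{proof}

\begin{lemma}[Domination Lemma]\label{lem:dom}
Let \Trim{} give the agents values $u^*_i$, and suppose that agents outside a set $N$ prefer only whole pieces. If an envy-free assignment from the same items to the agents of $N$ gives them values $u_i$, then $u^*_i\ge u_i$ for all $i\in N$.
\end{lemma}
\begin{proof}
Suppose that $A=\{i\in N:u_i>u^*_i\}$ is nonempty, and let $B$ be the set of items that $A$ holds in the given assignment. By Lemma \ref{lem:compare}, the pieces that \Trim{} cuts from $B$ are shortened and are preferred only by agents of $A$. As $|A|=|B|$, their holders are exactly the agents of $A$. Take a chain that ends in $B$. Its first piece in $B$ is preferred by the holder of a piece outside $B$, a contradiction.
\end{proof}

\section{Connected Pieces and Proportionality: the Algorithm}\label{sec:upper}
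Let $q_{kj}=F_k^{-1}(j/n)$, and let $I_{kj}=[q_{k,j-1},q_{kj}]$ be the $j$-th of the $n$ equal pieces of agent $k$. We show that a solution can be cut from items $I_{k_1,1},\dots,I_{k_n,n}$, where $(k_1,\dots,k_n)$ belongs to a list of only exponential length.

The list comes from a fractional version of the last-diminisher method \citep{Ste48}. Let $\Delta=\{x\in\mathbb R^n_{\ge0}:\sum_k x_k=n\}$, and think of $x_k$ as the weight of agent $k$. For $j=1,\dots,n$, order the agents by increasing $q_{kj}$, breaking ties by index. Remove one unit of weight, always taking it from the first agent who has some left. Let $y_{kj}(x)$ be the weight taken from $k$ at step $j$. It is continuous in $x$, and $\sum_k y_{kj}(x)=1$. Call $(k_1,\dots,k_n)$ a \emph{candidate} if, for some $x\in\Delta$, we have $y_{k_j,j}(x)>0$ for all $j$. The candidates depend only on the marks $q_{kj}$.

\begin{algorithm}
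\caption{A connected \EF{n}{n} allocation.}\label{alg:prop}
Ask every agent $k$ for the marks $q_{k1},\dots,q_{k,n-1}$.

For each candidate $(k_1,\dots,k_n)$:

\hspace{1cm}Run \Trim{} on $I_{k_1,1},\dots,I_{k_n,n}$.

\hspace{1cm}If every agent gets at least $1/n$, return this allocation.
\end{algorithm}

\begin{lemma}\label{lem:count}
The items of a candidate have disjoint interiors. There are at most $9^n$ candidates.
\end{lemma}
\begin{proof}
After step $j$, the agents who precede $k_j$ in that step have no weight left, while $k_{j+1}$ has some. So $q_{k_j,j}\le q_{k_{j+1},j}$, which is the first claim.

Among the agents with positive weight at the start of step $j$, let $a_j$ be the number who precede $k_j$, and let $a_j+b_j$ be the number whose weight runs out in that step. Then $a_j,b_j\ge0$, and $\sum_j(a_j+b_j)$ is the size $s$ of the support of $x$. The support and these $2n$ numbers determine, step by step, both $k_j$ and the agents who still have weight. Substituting $z=1/3$ in $\sum_s\binom{s+2n-1}{s}z^s=(1-z)^{-2n}$ gives $\binom{s+2n-1}{s}\le3^s(9/4)^n$. So the number of candidates is at most $\sum_s\binom ns3^s(9/4)^n=9^n$.
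\end{proof}

\begin{lemma}\label{lem:exist}
For some candidate, there is an \EF{n}{n} assignment of prefixes of its items.
\end{lemma}
\begin{proof}
For $p\in\Delta$ put $u_i=1/n+p_i-\min_l p_l$. Let $J_{kj}(p)$ be the longest prefix of $I_{kj}$ that every agent $i$ values at no more than $u_i$. It depends continuously on $p$. Let $N_{kj}(p)$ consist of the agents $i$ with $V_i(J_{kj}(p))=u_i$, together with $k$ if $J_{kj}(p)$ is whole. This set is nonempty, and for each $i$ the condition $i\in N_{kj}(p)$ is closed in $p$.

Consider triples $(p,x,z)$, where $p,x\in\Delta$ and $z$ consists of a probability vector $z_{kj}$ on the agents for each pair $k,j$. Put
\[
w_{ij}=\sum_k y_{kj}(x)\,z_{kj}(i),\qquad w_i=\sum_j w_{ij}.
\]
Then $\sum_i w_{ij}=1$ and $\sum_i w_i=n$. Map $(p,x,z)$ to the set of all $(p',x',z')$ such that:
\begin{itemize}
\item $p'$ is supported on the agents with the largest $w_i$;
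\item $x'$ is supported on the agents with the smallest $p_i$;
\item each $z'_{kj}$ is supported on $N_{kj}(p)$.
\end{itemize}
This correspondence has nonempty convex values and a closed graph. By Kakutani's theorem it has a fixed point $(p,x,z)$.

If $y_{kj}(x)>0$ then $x_k>0$, so $u_k=1/n=V_k(I_{kj})$. Hence
\begin{equation}\label{eq:tight}
y_{kj}(x)\,z_{kj}(i)>0\quad\Longrightarrow\quad V_i(J_{kj}(p))=u_i .
\end{equation}
Suppose the $w_i$ are not all $1$. An agent with $w_i<1$ has $p_i=0$, so $\min_l p_l=0$. Some agent $l$ has $p_l\ge1$, hence $u_l>1$, and hence $w_l=0$ by \eqref{eq:tight}. But $p_l>0$ requires $w_l$ to be largest, a contradiction.

So $(w_{ij})$ is doubly stochastic, and there is a permutation $j\mapsto i_j$ with $w_{i_j,j}>0$ for all $j$. Choose $k_j$ with $y_{k_j,j}(x)z_{k_j,j}(i_j)>0$; these form a candidate. Give $J_{k_j,j}(p)$ to $i_j$. By \eqref{eq:tight}, each agent $i$ gets exactly $u_i\ge1/n$, and she values no piece above $u_i$.
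\end{proof}

By the Domination Lemma, with $N$ the set of all agents, Algorithm \ref{alg:prop} succeeds on the candidate of Lemma \ref{lem:exist}. It calls \Trim{} at most $9^n$ times. With Lemma \ref{lem:wlog}, Theorem \ref{thm:upper} follows.

\section{Connected Pieces and Proportionality: Hard Instances}\label{sec:instances}
We start from the following result.

\begin{fact}[\citealp{CT07}, Theorem 2.2, in dimension two]\label{fact:ct}
Consider the functions $f:\{0,\dots,N-1\}^2\to\{0,\pm e_1,\pm e_2\}$ such that $p+f(p)$ always lies in the grid, and no two points at $\ell_\infty$-distance $1$ have opposite nonzero values. Every such $f$ has a zero. A randomized algorithm that finds a zero of every such $f$ makes $\Omega(N)$ evaluations in expectation on one of them.
\end{fact}

Let $n$ be large, $m=\lfloor n/1500\rfloor$ and $N=2^m$, and fix such an $f$. We translate $f$ into a circuit of size $O(m)$, and the circuit into a cake. In the cake, a bit is represented by the \emph{position} of a piece, and information is transmitted by the \emph{sizes} of pieces: an agent who compares two pieces forces her own to grow when the other one grows. If the positions violate a rule of the circuit, a chain of such comparisons will make certain pieces too large to fit.

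\subsection{The circuit}
The circuit has $d=2m$ \emph{blocks}. Each has nine \emph{wires}, numbered $0,\dots,8$; wires $1,\dots,7$ are \emph{inner}. A \emph{state} gives each wire a value in $\{0,1,*\}$ so that
\begin{equation}\label{eq:state}
\text{if a wire is not $0$, then all later wires of its block are $1$.}
\end{equation}
In particular a block has at most one $*$. A \emph{rule} belongs to a block and has a \emph{verdict} in $\{0,1\}$. It reads some inner wires, from any blocks, and \emph{accepts} certain Boolean words on them. It \emph{fires} in a state if the wires it reads are Boolean and form an accepted word. A state is \emph{stable} if, whenever a rule fires, all inner wires of its block equal its verdict.

Name the blocks $B^c_1,\dots,B^c_m$ for $c=1,2$. For $r\in\{2,\dots,6\}$, the wires numbered $r$ in $B^c_1,\dots,B^c_m$ spell a word. If it is Boolean, let $p^r_c\in\{0,\dots,N-1\}$ be the number it represents in the reflected Gray code. In this code $00\cdots0$ represents $0$ and $10\cdots0$ represents $N-1$. Two words that differ in a single bit represent consecutive numbers if that bit is the last one or is followed by $10\cdots0$.

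Let $(h_1(p),h_2(p))$ be $(1,1)$, $(0,1)$, $(0,0)$ or $(1,0)$ when $f(p)$ is $e_1$, $e_2$, $-e_1$ or $-e_2$ respectively, and $(0,0)$ when $f(p)=0$. The rules are as follows.
\begin{itemize}
\item For $i<m$, block $B^c_{i+1}$ has two rules, which read wires $1$ and $7$ of $B^c_i$. The rule with verdict $1$ accepts only $(0,1)$. The rule with verdict $0$ accepts the other three words.
\item Block $B^c_1$ has a rule for each verdict $b$ and each three-element set $S\subseteq\{2,\dots,6\}$. It reads the points $p^r=(p^r_1,p^r_2)$ for $r\in S$, and accepts if $h_c(p^r)=b$ for all three.
\end{itemize}
Any two sets $S$ intersect. So no Boolean assignment to the wires is accepted by two rules of one block with opposite verdicts.

\begin{lemma}\label{lem:circuit}
In a stable state, some $p^r$ is defined and is a zero of $f$.
\end{lemma}
\begin{proof}
Fix $c$. Suppose that in some block $B^c_i$ the wires $2,\dots,6$ are neither all $0$ nor all $1$, and take the least such $i$. By \eqref{eq:state}, its wires $1$ and $7$ read $(0,1)$. By stability the inner wires of the next block, if there is one, are all $1$, and those of all further blocks are $0$. So, whether or not such an $i$ exists, at least four of the five numbers $p^r_c$ are defined, and they differ by at most $1$. Taking both values of $c$, we get three indices $r$ whose points $p^r$ are defined and at mutual $\ell_\infty$-distance at most $1$.

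If $h_c$ equals $b$ at all three points, then the inner wires of $B^c_1$ equal $b$ and those of $B_2^c,\dots,B_m^c$ equal $0$. So all three points have $p_c=b(N-1)$.

Suppose none of the points is a zero. Their values contain no opposite pair, so they lie in one of four sets. If they lie in $\{e_1,-e_2\}$, then $h_1=1$, so $p_1=N-1$, which excludes $e_1$. Then $h_2=0$, so $p_2=0$, which excludes $-e_2$ as well. The set $\{-e_1,e_2\}$ is symmetric. If they lie in $\{e_1,e_2\}$, then $h_2=1$, which excludes $e_2$, and we are in the first case. The set $\{-e_1,-e_2\}$ is symmetric.
\end{proof}

Number the blocks $1,\dots,d$ in any order, and place block $k$ between two \emph{sections}, numbered $k-1$ and $k$. We replace the rules by \emph{programs}. A program reads wires, accepts and fires just as a rule does, but it has a direction instead of a verdict. A \emph{rightward} program of block $k$ has \emph{source} $k-1$ and \emph{target} $k$; a \emph{leftward} one has source $k$ and target $k-1$.
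\begin{itemize}
\item A rule with verdict $0$ becomes a rightward program, which also reads wire $8$ of its block and requires it to be $1$.
\item A rule with verdict $1$ becomes a leftward program, which also reads wire $0$ of its block and requires it to be $0$.
\item Each block gets two \emph{guards}, which read its nine wires. The rightward guard accepts only $1\cdots1$, and the leftward guard accepts only $0\cdots0$.
\end{itemize}
Two properties follow at once, the second by \eqref{eq:state}:
\begin{enumerate}
\item[(P1)] No Boolean assignment is accepted by two programs of one block with opposite directions.
\item[(P2)] A state in which no program fires is stable.
\end{enumerate}
Put $R=2^n$. For a program $P$ that reads $q$ wires, define its \emph{table} $T_P:\{0,\dots,R\}\to\{0,1\}$ by letting $T_P(A)=1$ exactly when $A=\sum_{r=1}^q\beta_r2^{r-1}$ for an accepted word $\beta$. Each entry can be computed with at most three evaluations of $f$, and $T_P(R)=0$.

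\subsection{The cake}
The construction has two parameters, $K\ge100$ and $0<\eta\le1/4$. Put
\begin{gather*}
\gamma=\frac1{10n},\qquad \rho=\frac{\gamma}{3K^{R}},\qquad \omega_A=\rho K^A\ \ (0\le A<R),\qquad U=\frac1\eta,\qquad \Theta=\frac{2U}{\gamma},\\
W=(d+1)(\Theta+U+2)-1,\qquad t_k=\frac{kW}{d+1},\qquad L=100n^2W .
\end{gather*}
It also uses, for each program $P$, a \emph{lookup function} $G_P$ on $[0,W]$. This is a continuous piecewise-linear function with $G_P(0)=0$ and slopes in $[1/2,3/2]$. The lookup functions are chosen in Section \ref{sec:lower}. Nothing else in the instance depends on $f$.

\paragraph{Slots.}
There are $n$ \emph{slots}; slot $j$ will stand for the $j$-th allocated piece from the left. Section $k$ has a \emph{main slot} $\mu_k$ and a \emph{port} $\pi_k$. A program that reads $q$ wires has a \emph{chain} of slots
\[
E_1,\dots,E_q,\ Z,\ D_1,\dots,D_q .
\]
The \emph{encoder} $E_r$ and the \emph{decoder} $D_r$ belong to the $r$-th wire that it reads. We call $Z$ its \emph{lookup slot}.

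From left to right we place section $0$, block $1$, section $1$, \dots, block $d$, section $d$, and then the lookup slots. Inside a block the wires come in order, and inside a wire all its encoders precede all its decoders. Thanks to the guards, every wire has some slots. So far there are at most $40(12m+3)+28m+76m+2(2m+1)\le 710m$ slots. Insert a \emph{filler} slot between any two consecutive ones, and add fillers at the right end until there are $n$ slots.

\paragraph{Agents.}
Each slot is the \emph{home} of one agent. The agent whose home is $\mu_k$ is \emph{main agent} $k$. She has a threshold $\theta_{kj}$ for each slot $j$:
\[
\begin{array}{c|ccccc}
j&\mu_k&\pi_k&\mu_l\ (l\ne k)&\pi_l\ (l\neq k)&\text{any other slot}\\ \hline
\theta_{kj}&\Theta&U+\gamma&\Theta+1&U+1+\gamma&\gamma
\end{array}
\]
Their sum is $W-\kappa$, where $\kappa=1-\gamma(n-d-1)\in[0.9,1]$.

All other agents are \emph{relays}. A relay has one or more \emph{input} slots. The input of a chain slot is its predecessor in the chain, and the input of $E_1$ is the main slot of the program's source. The inputs of $\pi_k$ are the last decoders of all programs with target $k$. The input of a filler is some main slot not adjacent to it. Here we identify a relay with her home. The input relation has no cycles, since main slots have no inputs.

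A relay's home and inputs are her \emph{special} slots; no two of them are adjacent. Each carries a \emph{gain}, a positive function on $[0,W]$. The gain of her home is $1$. The gain of an input is given below, where $K_r=K^{2^{r-1}}$ and $k$ is the block that contains the encoder or decoder:
\[
\begin{array}{l|l}
\text{input}&\text{gain}\\ \hline
\text{main slot}&\rho/\Theta\\
E_r&1\text{ on }[0,t_k],\quad K_r\text{ on }(t_k,W]\\
Z&G_P'\\
D_r&1\text{ on }[0,t_k],\quad 1/K_r\text{ on }(t_k,W];\quad\text{multiplied by $U/\rho$ if $r=q$}
\end{array}
\]

\paragraph{Valuations.}
We rescale the cake to $[0,nL+W]$ and every agent's total value to $nL+\kappa$. \emph{Zone} $j$ is the interval $[jL,jL+W]$, for $j=0,\dots,n$. Agent $i$ has an increasing function $\varphi_{ij}$ with $\varphi_{ij}(0)=0$ for each zone, and an offset $o_{ij}$ for each slot.

For main agent $k$, every $\varphi_{kj}$ is the identity and $o_{kj}=-\theta_{kj}$.

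For a relay $i$, fix $c_i>0$, independent of the lookup functions, such that $c_i$ times each of her gains is at most $1$. If slot $j$ is special, let $\varphi_{i,j-1}=\varphi_{ij}$ have derivative $c_i$ times its gain on $[0,W]$, and derivative $1$ elsewhere. Her remaining $\varphi_{ij}$ are the identity. Thus $|\varphi_{ij}(y)-y|\le W$ always. Her non-special slots have offset $-4W$. Her special slots have a common offset, chosen so that $\sum_j o_{ij}+\varphi_{in}(W)=\kappa$.

For all agents, and all points of the cake of the form $jL+y$ with $|y|\le L/3$, put
\[
F_i(jL+y)=jL+o_{i1}+\dots+o_{ij}+\varphi_{ij}(y),
\]
and interpolate linearly in between. Then $|F_i(x)-x|\le 5nW$ throughout. Since $L/3>10nW$, the densities are positive, and they are piecewise constant.

Call a connected allocation \emph{acceptable} if it is envy-free and gives every agent a value of at least $L$. These are exactly the connected \EF{n}{n+\kappa/L} allocations, so they include the connected \EF{n}{n} ones.

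\subsection{Reading a state from an allocation}
Fix an acceptable allocation. Write its $j$-th piece from the left as $[(j-1)L+a_j,\ jL+b_j]$, and call $s_j=b_j-a_j$ the \emph{size} of slot $j$. We assume nothing about who holds which slot.

\begin{lemma}\label{lem:layout}
We have $0\le a_1<b_1\le a_2<b_2\le\dots\le a_n<b_n\le W$, and every relay holds one of her special slots.
\end{lemma}
\begin{proof}
Every piece has length at least $L-10nW$. Hence all $a_j$ and $b_j$ lie in $[-10n^2W,\ W+10n^2W]\subseteq[-L/3,L/3]$, and agent $i$ values piece $j$ at
\begin{equation}\label{eq:value}
L+o_{ij}+\varphi_{ij}(b_j)-\varphi_{i,j-1}(a_j).
\end{equation}
For main agent $k$ this is $L+s_j-\theta_{kj}$. For a relay and a non-special slot it is at most $L+s_j-2W$. So a relay never holds a non-special slot of size at most $W$.

Let $J=\{j:s_j\le0\}$. The holder of a slot in $J$ is not a main agent, so she is a relay holding a special slot. By \eqref{eq:value} she would envy a special slot of positive size, so her home and her inputs all lie in $J$. The $|J|$ holders have distinct homes, which therefore exhaust $J$. Thus every slot of $J$ has an input in $J$. As there are no cycles, $J$ is empty.

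The other inequalities say that the pieces are disjoint and lie in the cake. They give $s_j\le W$, which proves the last claim.
\end{proof}

Give a wire of block $k$ the value $0$ if all its slots have $b_j\le t_k$, the value $1$ if all have $a_j\ge t_k$, and $*$ otherwise. By Lemma \ref{lem:layout} this satisfies \eqref{eq:state}. We call it the \emph{state of the allocation}.

An algorithm is free to slide a piece a little, so we cannot store a table entry at a location in the cake. We store it in a \emph{scale}: entry $A$ should govern the slope of $G_P$ over intervals of length about $\omega_A$, wherever they are. Call the allocation \emph{faithful} if, for every program $P$ with lookup slot $Z$ and every $A<R$,
\begin{equation}\label{eq:faithful}
\frac{\omega_A}{8}\le s_Z\le8\omega_A\quad\Longrightarrow\quad
\left|\frac{G_P(b_Z)-G_P(a_Z)}{s_Z}-1-\eta\,T_P(A)\right|\le\frac{\eta\gamma}{4}.
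\end{equation}
In general no function has this property on all intervals. Section \ref{sec:lower} shows that the exceptions can be hidden from the algorithm.

\subsection{The decoding lemma}
\begin{lemma}[Decoding Lemma]\label{lem:decode}
The state of a faithful acceptable allocation is stable.
\end{lemma}
\begin{proof}
By (P2) it suffices to show that no program fires.

\medskip\noindent\emph{Step 1: transfer functions.}
For each input slot $j$ we define a strictly increasing function $\psi_j$ on $(0,\infty)$ such that $\psi_j(s_j)$ is the integral of its gain over $[a_j,b_j]$. If $j$ is not a lookup slot, let $\psi_j(s)$ be $s$ times the average gain on $[a_j,b_j]$.

For the lookup slot $Z$ of $P$, let $\lambda=(G_P(b_Z)-G_P(a_Z))/s_Z$. Put $\lambda_A=\lambda$ if $s_Z\in[\omega_A/8,8\omega_A]$, and $\lambda_A=1+\eta T_P(A)$ otherwise. Prescribe $\psi_Z(s_Z)=\lambda s_Z$, and $\psi_Z(s)=\lambda_As$ on each $[\omega_A/2,2\omega_A]$. All these ratios $\psi_Z(s)/s$ lie in $[1/2,3/2]$, and two arguments with different ratios differ by a factor of at least $4$. So the prescribed values are strictly increasing. Interpolate linearly between them, and keep the ratio constant beyond the two extremes. Then $\psi_Z(s)\le3s/2$ everywhere. By faithfulness,
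\begin{equation}\label{eq:ratio}
|\lambda_A-1-\eta T_P(A)|\le\eta\gamma/4\qquad\text{for all }A<R.
\end{equation}

\medskip\noindent\emph{Step 2: the output of a program.}
Fix a program $P$. Let $\alpha_r\in[1,K_r]$ and $\delta_r\in[1/K_r,1]$ be the average gains of its inputs $E_r$ and $D_r$, without the factor $U/\rho$. Put $\Pi=\prod_r\alpha_r\delta_r$. Start with a number $s\in[\Theta,\Theta+1]$ at the main slot of the source, and apply the transfer functions along the chain. The number that reaches $Z$ is $z=(\rho s/\Theta)\prod_r\alpha_r$, and the number that reaches the port is
\[
\Out_P(s)=\frac{Us}{\Theta}\cdot\frac{\psi_Z(z)}{z}\cdot\Pi,\qquad\text{where } U\le\frac{Us}{\Theta}\le U+\frac\gamma2 .
\]
Put $\beta_r=0$ if $b_{E_r}\le t_k$, where $k$ is the block of $E_r$, and $\beta_r=1$ otherwise. If $\beta_r=0$ then $\alpha_r=1$. If $\beta_r=1$ then $\delta_r=1/K_r$, because $D_r$ lies to the right of $E_r$. In both cases
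\[
\alpha_r\delta_r\le1\qquad\text{and}\qquad \alpha_r\delta_rK_r^{\beta_r}\le\alpha_r\le K_r^{\beta_r}.
\]
Let $A=\sum_r\beta_r2^{r-1}$. It follows that $\Pi\le1$, and that $z\in[\omega_A/2,2\omega_A]$ whenever $\Pi>1/2$. Call $P$ \emph{live} if $\Pi>1/2$ and $T_P(A)=1$.

If $\Pi\le1/2$ then $\Out_P(s)\le\frac34(U+\gamma/2)$. If $\Pi>1/2$ then \eqref{eq:ratio} gives $\Out_P(s)\le U\lambda_A+3\gamma/4\le U+T_P(A)+\gamma$. If $P$ fires then $\Pi=1$ and $\beta$ is the accepted word. In summary,
\begin{equation}\label{eq:out}
\Out_P(s)\ \begin{cases}\le U+1+\gamma&\text{always},\\ \le U+\gamma&\text{if $P$ is not live},\\ \ge U+1-\gamma&\text{if $P$ fires}.\end{cases}
\end{equation}

Two live programs have the same bit $\beta$ on any wire they share. Indeed, suppose $P$ has $0$ and $P'$ has $1$. The decoder of $P$ lies to the right of the encoder of $P'$, so this wire contributes a factor of at most $1/K$ to the product $\Pi$ of $P$, and $P$ is not live. By (P1), no block has live programs in both directions. The sections lie on a path, so the arrows from source to target of the live programs form no cycle.

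\medskip\noindent\emph{Step 3: reference sizes.}
By recursion along these arrows, define
\[
x_k=\max\bigl(\{0\}\cup\{\Out_P(\Theta+x_l)-U-\gamma:\ P\text{ live, with source $l$ and target $k$}\}\bigr).
\]
By \eqref{eq:out}, $x_k\in[0,1]$. Put $\sigma_{\mu_k}=\Theta+x_k$. For every other slot, in the order of the input relation, let $\sigma$ be the maximum of $\psi_j(\sigma_j)$ over its inputs $j$. By \eqref{eq:out},
\[
\sigma_{\pi_k}\le U+1+\gamma\qquad\text{and}\qquad x_k=\max\{0,\ \sigma_{\pi_k}-U-\gamma\}.
\]
Chain slots and fillers have $\sigma_j\le3\rho K^R=\gamma$.

We claim that $s_j\ge\sigma_j$ for all $j$. Define the \emph{score} of slot $j$ at size $s$ as follows. For main agent $k$ it is $s-\theta_{kj}$. For a relay it is $s$ if $j$ is her home and $\psi_j(s)$ if $j$ is an input; her other slots have no score. Scores increase strictly with $s$. By \eqref{eq:value} and Lemma \ref{lem:layout}, each agent holds a slot that has a score, and she ranks such slots by their scores at the actual sizes $s_j$.

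At the sizes $\sigma_j$, every agent's highest score is at her home. For a relay this is the definition of $\sigma$. Main agent $k$ scores $x_k\ge0$ at home, at most $x_k$ at $\pi_k$, and at most $0$ elsewhere. Except when she is a main agent with $x_k=0$, an agent attains the same score at a second slot, which we call the \emph{parent} of her home. For a relay it is a maximizing input, and for main agent $k$ it is $\pi_k$. The parent relation has no cycles. Indeed, a cycle would contain a main slot, and from $\mu_k$ with $x_k>0$ the parents lead through $\pi_k$ and back along a live program to its source.

Let $J=\{j:s_j<\sigma_j\}$. The holder of a slot in $J$ has an actual score below her highest score at the sizes $\sigma$. She is not a main agent with $x_k=0$, since a negative score means a value below $L$. So her home has a parent, and by envy-freeness both lie in $J$. As before, the homes of the holders exhaust $J$. Thus every slot of $J$ has a parent in $J$, and $J$ is empty. This proves the claim.

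\medskip\noindent\emph{Step 4: a firing program causes an overflow.}
If a program with target $k$ fires, then $\sigma_{\pi_k}\ge U+1-\gamma$ and $x_k\ge1-2\gamma$. By Step 3,
\begin{equation}\label{eq:overflow}
s_{\mu_k}+s_{\pi_k}\ \ge\ \Theta+U+2-3\gamma\ >\ \Theta+U+2-\frac1{d+1}\ =\ t_{k+1}-t_k .
\end{equation}
Suppose a rightward program fires, and take one whose block $k$ is largest. Wire $8$ of block $k$ is $1$, so the slots of section $k$ have $a_j\ge t_k$. By \eqref{eq:overflow}, one of them has $b_j>t_{k+1}$. For $k=d$ this is impossible, since $t_{d+1}=W$. For $k<d$, all wires of block $k+1$ are then $1$, so its rightward guard fires, contrary to the choice of $k$.

Suppose a leftward program fires, and take one whose block $k$ is smallest. Wire $0$ of block $k$ is $0$, so the slots of section $k-1$ have $b_j\le t_k$, and one of them has $a_j<t_{k-1}$. For $k=1$ this is impossible, and for $k>1$ the leftward guard of block $k-1$ fires. So no program fires.
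\end{proof}

\section{Connected Pieces and Proportionality: Lower Bounds}\label{sec:lower}
By Lemmas \ref{lem:circuit} and \ref{lem:decode}, a faithful acceptable allocation yields a zero of $f$ after at most five more evaluations. It remains to simulate a cake-cutting algorithm so that its output is faithful and each query uses only $O(1)$ table entries.

Call an evaluation of some $G_P$ or $G_P^{-1}$ a \emph{probe}. Before the run we probe each $G_P$ at $0$ and $W$. After that, every $F_i$ is known outside the zones that carry a lookup function, so a query needs at most two probes. After the run we probe each $G_P$ at $a_Z$ and $b_Z$. A run with $Q$ queries thus makes at most $Q'=2Q+4n$ probes. In both proofs, $K$ is chosen sufficiently large in terms of $n$ and $Q$.

\subsection{Randomized algorithms}
\begin{proof}[Proof of Theorem \ref{thm:lower}]
Suppose the algorithm makes at most $Q_0$ queries in expectation on every instance. Stop it after $Q=\lceil10Q_0\rceil$ queries. It still succeeds with probability greater than $1/2$. Take $\eta=\rho/2$.

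\medskip\noindent\emph{The lookup functions.}
These are random, and independent for different programs. Fix a program, with table $T$. For each $A<R$ take a grid on the real line with spacing $\ell_A=K^{1/2}\omega_A$ and an independent uniformly random shift. The grids $A,\dots,R-1$ together cut the line into \emph{cells of level} $A$. The whole line is the only cell of level $R$. For each cell $C$ of level $A<R$, with left endpoint $c$, draw $\xi_C$ independently and uniformly from $[0,K^{1/4}\ell_A]$. Put
\[
Y_A(y)=\xi_C+\bigl(T(A)-T(A+1)\bigr)(y-c)\quad(y\in C),\qquad H_A=\sum_{A\le B<R}Y_B .
\]
Then $H_A$ is affine with slope $T(A)$ on every cell of level $A$. Also $|Y_A|\le2K^{3/4}\omega_A$, so
\begin{equation}\label{eq:tail}
|H_0-H_A|\le4K^{-1/4}\omega_A\quad(A<R),\qquad |H_0|\le1 .
\end{equation}
Let $H$ equal $H_0$ at all points at distance at least $\rho=\omega_0$ from every grid, and interpolate linearly across the remaining intervals. These have length at least $2\rho$, so the slopes of $H$ are at most $1/\rho$ in absolute value. Define
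\[
G(y)=y+\eta\bigl(H(y)-H(0)\bigr).
\]
Its restriction to $[0,W]$ is a lookup function, and $|G(y)-y|\le\rho$ everywhere.

\medskip\noindent\emph{Safe probes.}
Call a number \emph{safe} if, for every $A$, its distance from grid $A$ exceeds $8\omega_A$. Suppose that the arguments of all probes, including $0$, are safe. For a safe $y$, the function $G$ has slope $1+\eta T(0)$ on $[y-\rho,y+\rho]$. Therefore
\begin{equation}\label{eq:answers}
G(y)=y+\eta\bigl(H_0(y)-H_0(0)\bigr),\qquad G^{-1}(y)=y-\frac{G(y)-y}{1+\eta T(0)} .
\end{equation}
Moreover, an acceptable output is faithful. For if $\omega_A/8\le s_Z\le8\omega_A$, then the safe points $a_Z$ and $b_Z$ lie in one cell of level $A$. By \eqref{eq:tail},
\[
|H(b_Z)-H(a_Z)-T(A)s_Z|\le8K^{-1/4}\omega_A\le64K^{-1/4}s_Z ,
\]
which gives \eqref{eq:faithful} for large $K$.

\medskip\noindent\emph{The simulation.}
The simulator draws the shifts and answers every probe by \eqref{eq:answers}, producing $H_0(y)$ as follows. A cell $C$ of level $A$ is \emph{visited} once it contains the argument of a probe. It then stores the first such argument $y_C$ and the value $H_A(y_C)$. The cell of level $R$ counts as visited from the start, with $H_R=0$. Given a new argument $y$, find the lowest level $A$ at which its cell $C$ is visited, and compute
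\[
H_A(y)=H_A(y_C)+T(A)(y-y_C).
\]
For every $B<A$, draw $Y_B(y)$ uniformly from $[0,K^{1/4}\ell_B]$. This gives $H_B(y)$ for all $B\le A$. A probe uses only the entries $T(A)$ and $T(0)$. If the answers ever take the algorithm outside its specification, the simulator gives up.

Compare this with the run in which \eqref{eq:answers} is applied to the true $H_0$. Condition on the shifts and on the history, including the stored values. The true values $Y_B(y)$ in unvisited cells are independent and uniform on the simulator's intervals translated by at most $\ell_B$. So the two runs can be coupled, with the same shifts, to agree except with probability $Q'RK^{-1/4}$.

Next we bound the probability of an unsafe argument in the simulation. Fix the coins of the algorithm and the simulator's uniform draws, indexed by probe number and level. The run now depends on the shifts only through the level $A$ and the earlier probe $y_C$ that are found at each probe. These have at most $((R+1)Q')^{Q'}$ joint outcomes. Hence all probes belong to a set of at most $Q'((R+1)Q')^{Q'}$ possible probes that does not depend on the shifts. Each of them has an unsafe argument with probability at most $16RK^{-1/2}$.

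Both error probabilities tend to $0$ as $K\to\infty$; choose $K$ so that their sum is below $1/6$. Outside these two events, the simulated run is a true run on the random instance and all its arguments are safe. So, for every $f$, with probability at least $1/3$ we get a faithful acceptable allocation, and hence a zero of $f$, using $O(Q+n)$ evaluations. Repeating until a zero is found takes $O(Q+n)$ evaluations in expectation. By Fact \ref{fact:ct}, $Q+n=\Omega(2^m)$, so $Q_0=2^{\Omega(n)}$.
\end{proof}

\subsection{Deterministic algorithms with slack}
In the last proof $\eta$ was tiny, so $L$ was huge and the slack $\kappa/L$ negligible. Against a deterministic algorithm we can choose the lookup functions adaptively and keep $\eta$ constant.

\begin{proof}[Proof of Theorem \ref{thm:robust}]
Let the algorithm make at most $Q$ queries, and take $\eta=1/4$. Then $W=O(n^2)$ and $L=O(n^4)$, whatever $K$ is. For large $n$ we have $\kappa/L\ge n^{-5}$, so the algorithm's output is acceptable.

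Fix a program, with table $T$. Let $\chi:\mathbb R\to[1,5/4]$ equal $1+T(A)/4$ on each interval $[\ln(\omega_A/8),\ln(8\omega_A)]$, be linear between these intervals, and be constant beyond the extreme ones. It is $\nu$-Lipschitz for $\nu=1/\ln(K/64)$. Put $g(s)=s\,\chi(\ln|s|)$ and $g(0)=0$. For large $K$ this function is strictly increasing, and evaluating $g$ or $g^{-1}$ takes $O(1)$ table entries.

We keep a set of recorded points with values $G(x)$, starting with $G(0)=0$. To evaluate $G$ at a new point $x$, take the nearest recorded point $x'$ and record
\begin{equation}\label{eq:extend}
G(x)=G(x')+g(x-x').
\end{equation}
To evaluate $G^{-1}$ at a new value $v$, take the recorded point $x'$ whose value is nearest to $v$. Record $x=x'+g^{-1}(v-G(x'))$ with $G(x)=v$, so that \eqref{eq:extend} holds again.

We claim that after $i$ probes, any two recorded points satisfy
\begin{equation}\label{eq:invariant}
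|G(x)-G(z)-g(x-z)|\le\epsilon_i|x-z|,\qquad\text{where }\epsilon_i=4\nu(3^i-1).
\end{equation}
Choose $K$ so that $\epsilon_{Q'}\le\gamma/16$. Then \eqref{eq:invariant} implies that $G$ is increasing on the recorded points, with difference quotients in $[11/12,4/3]$.

Assume \eqref{eq:invariant} for $i$, and let $x$ be the next new point. First, $|x-x'|\le2|x-z|$ for every earlier point $z$. This is clear for a probe of $G$. For a probe of $G^{-1}$, the value $v$ lies between $G(x')$ and $G(x'')$ for a recorded neighbor $x''$ of $x'$. The point $x$ lies on the same side of $x'$ as $x''$, and
\[
|x-x'|\le|v-G(x')|\le\tfrac12|G(x'')-G(x')|\le\tfrac23|x''-x'| ,
\]
which gives the inequality. Now put $r=x-z$. Both $x-x'$ and $x'-z$ are at most $3|r|$ in absolute value. For $0<|s|\le3|r|$,
\[
\bigl|g(s)-s\,\chi(\ln|r|)\bigr|\le\nu|s|\,\bigl|\ln|s/r|\bigr|\le4\nu|r| .
\]
Hence $|g(x-x')+g(x'-z)-g(r)|\le8\nu|r|$. By \eqref{eq:extend}, the left side of \eqref{eq:invariant} is at most $(3\epsilon_i+8\nu)|r|=\epsilon_{i+1}|r|$. This proves the claim.

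At every moment, linear interpolation of the recorded values gives lookup functions consistent with all the answers. So the algorithm stops with an allocation that is acceptable for every such completion. By Lemma \ref{lem:layout}, $a_Z$ and $b_Z$ lie in $[0,W]$ and can be probed. Complete the lookup functions after these last probes. By \eqref{eq:invariant} and $\epsilon_{Q'}\le\eta\gamma/4$, the allocation is faithful. We have found a zero of $f$ with $O(Q+n)$ evaluations, so $Q=2^{\Omega(n)}$ by Fact \ref{fact:ct}. For the last sentence of the theorem take $\epsilon=n^{-7}$.
\end{proof}

\section{Connected Pieces and Polynomially Many Queries}\label{sec:poly}
Let $\tau=1/(2n-1)$. We serve the agents one at a time. A \emph{$\tau$-allocation} gives disjoint intervals to some of the agents, each worth at least $\tau$ to its holder, so that nobody values an allocated piece above her \emph{level}. The level of a served agent is the value of her piece, and the level of an unserved agent is $\tau$.

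\begin{lemma}[Extension Lemma]\label{lem:extend}
Suppose a $\tau$-allocation serves a set $S$ with prefixes of distinct items, out of $r\le3n$ disjoint items. With $O(n^5\log n)$ queries we can find another such $\tau$-allocation that serves a superset of $S$, and in which nobody values an unused item above her level.
\end{lemma}
\begin{proof}
Add $n$ imaginary items, each with uniform density and worth $\tau$ to every real agent. Add $r$ imaginary agents, who value a prefix by the fraction of its item's length that it covers. Run \Trim{}. Some piece is whole, so the imaginary agents prefer only whole pieces.

Let $u_i$ be the old levels. Giving each unserved agent an imaginary item turns the old allocation into an envy-free assignment with values $u_i$. By the Domination Lemma, the new values satisfy $u^*_i\ge u_i$. The new prefix of each item contains the old one: either it is whole, or its real holder $k$ values it at $u^*_k\ge u_k$.

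Consider the graph that joins each real agent to the real items whose new prefixes she prefers. Let $A=\{i:u^*_i>u_i\}$. Match the agents of $A$ to their new items, which are real because $u^*_i>\tau$. Match the agents of $S\setminus A$ to their old items, which they still prefer. By Lemma \ref{lem:compare}, with the new assignment as the first one, no item is used twice. So one matching covers $S\cup A$. Another, given by \Trim{}, covers all shortened real items.

By the theorem of \citet{MD58}, if one matching covers a set on one side of a bipartite graph and another covers a set on the other side, then a single matching covers both. Allocate the new prefixes according to such a matching. Unmatched agents have $u^*_i=\tau$, so this is a $\tau$-allocation with levels $u^*_i$. Unused items were left whole by \Trim{}, so no agent $i$ values them above $u^*_i$.
\end{proof}

\begin{algorithm}
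\caption{A connected \EF{n}{2n-1} allocation.}\label{alg:poly}
Start with nobody served. While some agent $z$ is unserved:

\hspace{.6cm}Let $z$ partition the cake into $2n-1$ intervals worth $\tau$ each. Call the current pieces \emph{old}.

\hspace{.6cm}Repeat until the number of served agents grows:

\hspace{1.2cm}Take as items the old pieces and the intervals of $z$ that overlap no old piece.

\hspace{1.2cm}Apply Lemma \ref{lem:extend}. The old pieces are now the allocated prefixes of old pieces.

\hspace{1.2cm}If $z$ is unserved and one of her intervals is an unused item, give it to her.
\end{algorithm}

In Algorithm \ref{alg:poly}, two intervals overlap if their interiors meet. During the inner loop old pieces only shrink or vanish, so an interval of $z$ that has become an item remains one. Hence the Extension Lemma always applies. By its last clause, the final line preserves a $\tau$-allocation.

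\begin{lemma}
The inner loop ends after at most $1+\log_2n$ iterations.
\end{lemma}
\begin{proof}
Consider an iteration that starts with $p$ old pieces and serves no new agent. Since $z$ is unserved, she values each old piece at no more than $\tau$, so it overlaps at most two of her intervals. Thus at least $2n-1-2p$ of her intervals are items. All of them are used, or $z$ would be served. At most $n-1$ pieces are allocated, so the number $p'$ of remaining old pieces is at most $2p-n$. That is, $n-p'\ge2(n-p)$. Since $1\le n-p\le n$ throughout, there are at most $\log_2n$ such iterations.
\end{proof}

The algorithm therefore applies the Extension Lemma $O(n\log n)$ times and ends with a $\tau$-allocation that serves everyone. With Lemma \ref{lem:wlog}, Theorem \ref{thm:poly} follows.

\section{Future Work}
Half of the proportional share costs polynomially many queries, and all of it costs exponentially many. We have not located the transition:
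\begin{quote}
For which constants $c$ between $1/2$ and $1$ can envy-free intervals worth $c/n$ be found with polynomially many queries?
\end{quote}
We also do not know whether Theorem \ref{thm:robust} extends to randomized algorithms. Finally, the constants in the exponents of Theorems \ref{thm:upper} and \ref{thm:lower} are far apart, and we have not tried to optimize them.

\end{document}
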